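\documentclass[reqno,11pt]{amsart}
\usepackage[top=2.2cm,bottom=2.2cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\p{\partial}
\def\d{\,\mathrm{d}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\dv{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\l{\langle}
\def\r{\rangle}
\def\L{\mathcal{L}}
\def\P{\mathcal{P}}
\def\T{\mathcal{T}}
\def\K{\mathcal{K}}
\def\Y{\mathcal{Y}}
\def\hA{\hat{A}}
\def\hB{\hat{B}}
\def\ddt{\tfrac{\mathrm{d}}{\mathrm{d}t}}

\begin{document}

\title[Ghost effect limit from the Boltzmann equation]{Ghost effect limit from the Boltzmann equation with large temperature variations in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

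\begin{ab% (front matter continues)
\end{ab}
\begin{abstract}
We derive the time-dependent ghost effect system from the hard-sphere Boltzmann equation in $\R^3$. The Mach, Strouhal and Knudsen numbers have the same small order $\eps$, while the temperature variations are of arbitrary size. The data have Sobolev regularity and may generate both acoustic waves and a kinetic initial layer. We prove existence and uniform bounds on a time interval independent of $\eps$, and strong local convergence. The heat flux produces a term of order $1/\eps$ in the acoustic energy. Adapting an idea of Jiang, Wang, Wu and Zhang, we use the conservation laws to exchange it for a total time derivative and a loss of one spatial derivative, which the dissipation recovers. No time derivative enters our norms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Boltzmann equation with large temperature variations}
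On the time scale at which viscosity and heat conduction act, a gas of hard spheres is described by
\begin{equation}\label{BE}
\eps\p_tF_\eps+v\cdot\nabla_xF_\eps=\tfrac1\eps Q(F_\eps,F_\eps)\quad\text{in }\R_+\times\R^3\times\R^3,\qquad F_\eps|_{t=0}=F^{in}_\eps\ge0 .
\end{equation}
We write the symmetric collision operator as $Q(f,g)=Q^+(f,g)-\frac12(f\nu[g]+g\nu[f])$, where
\[
Q^+(f,g)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f(v_*')g(v')\d\sigma\d v_*,\qquad \nu[f]=\int_{\R^3}|v-v_*|f(v_*)\d v_* .
\]
Here $\mathrm{d}\sigma$ is the normalized surface measure and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$.

A slow flow has nearly constant pressure, but its temperature need not be nearly constant. The relevant equilibria are therefore the Maxwellians at rest with unit pressure,
\[
M_\theta(v)=\frac1\theta\,\frac1{(2\pi\theta)^{3/2}}\,e^{-\frac{|v|^2}{2\theta}},\qquad\theta>0 .
\]
Suppose that $F_\eps=M_{\theta(t,x)}+O(\eps)$ has bulk velocity $\eps u$. Formal expansions then lead to the \emph{ghost effect system}
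\begin{equation}\label{ghost}
\begin{cases}
\rho\theta=1,\qquad \p_t\rho+\dv(\rho u)=0,\qquad \tfrac52\dv u=\dv(\kappa(\theta)\nabla\theta),\\[1mm]
\p_t(\rho u)+\dv\Pi+\nabla\pi=0,\\[1mm]
\Pi=\rho u\otimes u-\mu(\theta)D(u)+\tau_1(\theta)\nabla^2\theta+\tau_2(\theta)\nabla\theta\otimes\nabla\theta,
\end{cases}
\end{equation}
with $D(u)=\nabla u+\nabla u^{T}-\frac23(\dv u)\mathrm{Id}$. The last two terms of $\Pi$ are thermal stresses. They are absent from the Navier--Stokes--Fourier equations. Through the infinitesimal velocity $\eps u$ they act on the temperature at leading order. Our aim is to prove this limit.

\subsection{Historical remarks}
When the temperature varies by $O(\eps)$, equation \eqref{BE} leads to the incompressible Navier--Stokes--Fourier system. That limit is well understood for both smooth and renormalized solutions; see \cite{BGL,DEL,GSR,Guo}. Temperature variations of order one are allowed in the compressible Euler limit \cite{Caf,GJJ}. However, bounded times in the Euler scaling correspond to $t=O(\eps)$ in \eqref{BE}.

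Slow flows driven by thermal stress were studied by Kogan, Galkin and Fridlender \cite{KGF}. Formal derivations are also found in \cite{DEL,Bob,BLUY} and in the work of Sone and his collaborators \cite{Sone}, from which the name comes. Levermore, Sun and Trivisa \cite{LST1} proved local well-posedness for a system of the form \eqref{ghost}.

Two rigorous derivations from the Boltzmann equation are closest to ours. Huang, Wang, Wang and Yang \cite{HWWY} treated a one-dimensional diffusion wave of small strength. Esposito, Guo, Marra and Wu \cite{EGMW} treated the stationary problem in a bounded three-dimensional domain, for a wall temperature whose gradient is small independently of $\eps$. To our knowledge, the time-dependent limit has remained open in more than one space dimension, and for large temperature variations.

More is known when the starting point is a fluid model. M\'etivier and Schochet \cite{MS} proved the low Mach number limit of the non-isentropic Euler equations for ill-prepared data. Alazard \cite{Ala} did so for the Navier--Stokes--Fourier equations with large temperature variations. See \cite{LST2} for a model with dispersive corrections, and \cite{JLM} for recent work near planar diffusion waves. Our theorem is a kinetic counterpart of Alazard's at fixed Reynolds number.

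The method comes from a different singular limit. Jiang, Wang, Wu and Zhang \cite{JWWZ} derived incompressible Euler shear flows with a Prandtl layer from the Boltzmann equation in a half-space. In their problem, the gradient of the local Maxwellian creates a singular macroscopic term. They rewrite one factor with a conservation law, integrate by parts in time, and eliminate the new time derivative with a second conservation law. This costs only a spatial derivative, which they recover by analyticity. An earlier form of the argument appears in \cite{WWZ} for the compressible Navier--Stokes equations.

\subsection{Notations}
Let $\l v\r=(1+|v|^2)^{1/2}$ and $X_\ell=L^2(\l v\r^{2\ell}\d v)$. We write $H^sX_\ell=H^s(\R^3_x;X_\ell)$, and $\p^\alpha$ always denotes derivatives in $x$. The Leray projector is $\mathbb P$, and $(\cdot,\cdot)$ is the $L^2_x$ product or the corresponding duality. Given $N$ and $k$, set
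\[
\Y_T=C([0,T];H^{N+1}X_k)\cap L^2(0,T;H^{N+1}X_{k+1/2}).
\]
A function $f$ is \emph{microscopic} if $\int(1,v,|v|^2)f\d v=0$. Such functions form a subspace $X_\ell^\perp$ of $X_\ell$ for $\ell\ge4$. This condition does not involve $\theta$, so it is preserved by differentiation in $(t,x)$.

The null space of $\L=\L_\theta=2Q(M_\theta,\cdot)$ is spanned by
\[
\chi_0=\p_\theta M_\theta=\frac{|v|^2-5\theta}{2\theta^2}M_\theta,\qquad \chi=(\chi_1,\chi_2,\chi_3)=\frac v\theta M_\theta,\qquad \chi_4=\frac{|v|^2}{5\theta}M_\theta .
\]
These functions are orthogonal in $L^2(M_\theta^{-1}\d v)$, whose norm we denote by $|\cdot|_M$. Let $\P f$ be the element of the null space with the same mass, momentum and energy as $f$, and let $\P^\perp=1-\P$. We use the following classical facts \cite{CIP}. One has $\L=-\nu[M_\theta]+\K$, with $\nu[M_\theta]\sim\l v\r$ and $\K$ compact and self-adjoint on $L^2(M_\theta^{-1}\d v)$. Moreover,
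\begin{equation}\label{gap}
-\l\L f,f\r_M\ge c_0|\l v\r^{1/2}\P^\perp f|_M^2 .
\end{equation}
By scaling, these facts hold uniformly for $\theta$ in a compact subset of $(0,\infty)$.

Let $\L^{-1}$ be the inverse on microscopic functions; see also Lemma \ref{LemW}. Put $\hA=\L^{-1}\P^\perp(v\otimes\chi)$ and $\hB=\L^{-1}(v\chi_0)$. The coefficients in \eqref{ghost} are the following smooth functions of $\theta$:
\begin{equation}\label{coef}
\begin{gathered}
\mu=-\int v_1v_2\hA_{12}\d v,\qquad \kappa=-\tfrac12\int v_1|v|^2\hB_1\d v,\qquad
\tau_1=\int v_1v_2\,\L^{-1}\P^\perp(v_1\hB_2+v_2\hB_1)\d v,\\
\tau_2=\int v_1v_2\,\L^{-1}\P^\perp\big(v_1\p_\theta\hB_2+v_2\p_\theta\hB_1-2Q(\hB_1,\hB_2)\big)\d v .
\end{gathered}
\end{equation}
By \eqref{gap}, $\mu=-\theta\l\L\hA_{12},\hA_{12}\r_M$ and $\kappa=-\theta^2\l\L\hB_1,\hB_1\r_M$ are positive.

\subsection{Main result}
Fix an even integer $N\ge4$ and numbers $0<\theta_-\le1\le\theta_+$ and $A_0>0$. Put $I=[\theta_-/2,2\theta_+]$. We consider data
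\begin{equation}\label{data}
\begin{gathered}
F^{in}_\eps=M_{\theta^{in}}+\eps f^{in}_\eps\ge0,\qquad \theta_-\le\theta^{in}(x)\le\theta_+,\\
\|\theta^{in}-1\|_{H^{N+1}}+\sum_{|\alpha|\le N+1}\big\|M_{\theta^{in}}^{-1/2}\p^\alpha f^{in}_\eps\big\|_{L^2_{x,v}}\le A_0 .
\end{gathered}
\end{equation}

\begin{theorem}\label{main}
There is $k_0=k_0(I)$ such that, for every $k\ge k_0$, the following holds with constants $T,\eps_0,K>0$ depending only on $N,k,\theta_\pm,A_0$.

\emph{(i)} For $0<\eps\le\eps_0$, problem \eqref{BE}, \eqref{data} has a unique solution with $F_\eps-M_1\in\Y_T$. It is nonnegative and has the form $F_\eps=M_{\theta_\eps}+\eps\psi_\eps$, where $\theta_\eps$ takes values in $I$ and
\[
\sup_{[0,T]}\big(\|\theta_\eps-1\|_{H^{N+1}}+\|\psi_\eps\|_{H^NX_k}\big)+\|\psi_\eps\|_{L^2(0,T;H^{N+1}X_k)}\le K .
\]

\emph{(ii)} Assume also that $\int vf^{in}_\eps\d v\rightharpoonup j^{in}$ in $L^2$ as $\eps\to0$. Then
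\[
\theta_\eps\to\theta\ \text{ in }C([0,T];H^N_{loc}),\qquad \psi_\eps\to u\cdot\chi+\hB\cdot\nabla\theta\ \text{ in }L^2(0,T;H^{N-1}_{loc}X_k).
\]
Here $(\theta,u)$ solves \eqref{ghost} with $\theta(0)=\theta^{in}$ and $\mathbb P(\rho u)(0)=\mathbb Pj^{in}$, the momentum equation being read as $\p_t\mathbb P(\rho u)+\mathbb P\dv\Pi=0$. It is the only such solution with $\inf\theta>0$, $\theta-1\in L^\infty(0,T;H^{N+1})$ and $u\in L^\infty(0,T;H^N)$.
\end{theorem}

\begin{remark}
In particular $F_\eps\to M_\theta$ and $\frac1\eps\int vF_\eps\d v\to\rho u$. Both $A_0$ and $\theta_+/\theta_-$ are arbitrary, and the data satisfy no compatibility condition. For example, $F^{in}_\eps$ may be the local Maxwellian with pressure $1+\eps p^{in}$, velocity $\eps u^{in}$ and temperature $\theta^{in}$, for any $p^{in},u^{in}\in H^{N+1}$.
\end{remark}

\begin{remark}
The theorem is local in time and does not treat walls. Part (i) holds on $\mathbb T^3$ with the same proof. Part (ii) uses the dispersion of sound in $\R^3$.
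\end{remark}

\subsection{Sketch of ideas and novelties}
We choose $\theta$ so that $F=M_\theta+\eps(p\chi_4+u\cdot\chi+G)$ with $G$ microscopic. As in \cite{Ala}, we estimate $(\theta,\eps p,\eps u)$ with one more derivative than $(p,u)$. In the kinetic estimate of order $N+1$, the terms of size $1/\eps$ vanish because $M_\theta$ is even in $v$. This estimate bounds $G$ in $L^2_tH^{N+1}$, provided that $(p,u)$ is bounded in $L^\infty_tH^N\cap L^2_tH^{N+1}$.

The latter bound is the main difficulty. The heat flux is of order one, so the energy identity for $(p,u)$ contains
\[
-\frac1\eps\int\theta\zeta\cdot\nabla p\d x,\qquad \zeta=\frac{2\kappa(\theta)}{5\theta}\nabla\theta .
\]
Here we use the idea of \cite{JWWZ}. The momentum law $\frac1\eps\nabla p=-\p_t(u/\theta)-\frac1\eps\dv\Sigma$, in which $\Sigma$ is the stress of $G$, turns this term into
\[
\ddt\int\zeta\cdot u\d x-\int\p_t(\theta\zeta)\cdot\frac u\theta\d x+\frac1\eps\int\theta\zeta\cdot\dv\Sigma\d x .
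\]
The mass and energy laws express $\p_t\theta$ through the heat flux. The second integral therefore costs one spatial derivative on $G$ and one on $u$, and the dissipation controls both. In a fluid model this step corresponds to the effective velocity of \cite{Ala}.

The third integral raises a kinetic difficulty: there is no parabolic smoothing, so $\nabla^2\theta$ is not available at top order. We split $\zeta$ into a part with one more derivative and a part with a factor $\eps$. A second integration by parts in time, again combined with the conservation laws, controls the error in the laws of Newton and Fourier. We never differentiate the equation in time, and this is why initial layers are allowed.

Large velocities are handled by the single weight $M_\theta+\eps^2\l v\r^{-2k}$. It plays the role of the splittings in \cite{Caf,GMM} and puts no restriction on $\theta_+/\theta_-$. For the convergence we follow the principle of \cite{MS} that sound leaves every compact set. A theorem of Koch and Tataru \cite{KT} lets us dispense with the pointwise decay of $\theta-1$ assumed in \cite{MS,Ala}.

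\subsection{Organization of this paper}
Section \ref{S2} derives the conservation laws and the remainder equation. Section \ref{S3} studies the collision operator and constructs solutions for fixed $\eps$. Section \ref{S4} contains the uniform estimates and proves part (i) of Theorem \ref{main}. Section \ref{S5} proves part (ii).

\section{Macro-micro expansion}\label{S2}
We drop the subscript $\eps$ until Section \ref{S5}, and we set $\T=\eps\p_t+v\cdot\nabla_x$.

\subsection{Fluid variables and conservation laws}
We use a variant of the decomposition of Liu, Yang and Yu \cite{LYY}. Define
\begin{equation}\label{theta}
\theta=\frac{2+\int|v|^2F\d v}{5\int F\d v},\qquad \psi=\frac{F-M_\theta}\eps .
\end{equation}
Since $\int M_\theta\d v=1/\theta$ and $\int|v|^2M_\theta\d v=3$, we have $\int(|v|^2-5\theta)\psi\d v=0$. Thus $\P\psi$ has no component along $\chi_0$, and
\[
\psi=p\chi_4+u\cdot\chi+G,\qquad p=\tfrac13\int|v|^2\psi\d v,\qquad j:=\frac u\theta=\int v\psi\d v,\qquad\int\psi\d v=\frac{3p}{5\theta},
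\]
with $G$ microscopic. Equation \eqref{BE} becomes
\begin{equation}\label{kin}
\T(M_\theta+\eps\psi)=\L G+\eps Q(\psi,\psi).
\end{equation}
Let $\Sigma=\int v\otimes v\,G\d v$ and $q=\frac12\int v|v|^2G\d v$. The moments of \eqref{kin} are
\begin{equation}\label{CL}
\begin{cases}
\p_t\big(\theta^{-1}(1+\tfrac35\eps p)\big)+\dv j=0,\\
\eps\p_tj+\nabla p+\dv\Sigma=0,\\
\tfrac35\eps\p_tp+\dv(u+\tfrac25q)=0 .
\end{cases}
\end{equation}
The first and third laws give
\begin{equation}\label{heat}
(1+\tfrac35\eps p)\p_t\theta+u\cdot\nabla\theta+\tfrac25\theta\dv q=0 .
\end{equation}
Put $V=(\theta-1,\eps p,\eps u)$. If $\theta\in I$ and $|\eps p|\le1$, it follows that
\begin{equation}\label{dt}
\|\p_t\theta\|_{H^s}\le C(\|u\|_{H^s}+\|q\|_{H^{s+1}})\quad(s\le N),\qquad\|\p_tV\|_{H^N}\le C\|(p,u,q,\Sigma)\|_{H^{N+1}},
\end{equation}
where $C$ depends only on $N$, $I$ and $\|V\|_{H^{N+1}}$.

\subsection{The remainder equation}
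We subtract the first Chapman--Enskog term:
\begin{equation}\label{Gbar}
G=\bar G+g,\qquad \bar G=\hB\cdot(\nabla\theta+\tfrac25\eps\theta\nabla p)+\eps\hA:\nabla u .
\end{equation}
Apply $\P^\perp$ to \eqref{kin}. Since $\P^\perp(v\chi_0)=v\chi_0$ and $\P^\perp(v\chi_4)=\frac25\theta v\chi_0$, we obtain
\begin{equation}\label{rem}
\eps^2\p_tG-\L g=\eps\mathcal R,\qquad \mathcal R=Q(\psi,\psi)-\P^\perp\big[v\cdot\nabla G+(\T\theta)(p\,\p_\theta\chi_4+u\cdot\p_\theta\chi)\big].
\end{equation}
The function $\hA$ is even and $\hB$ is odd. By isotropy,
\begin{equation}\label{const}
\Sigma=\eps\Sigma_1,\quad \Sigma_1=-\mu D(u)+r_1,\qquad q=-\kappa\nabla\theta+\eps q_1,\quad q_1=-\tfrac25\theta\kappa\nabla p+r_2,
\end{equation}
where $r=(r_1,r_2)=\frac1\eps\int(v\otimes v,\frac12v|v|^2)\,g\d v$.

\section{Solutions for a fixed Knudsen number}\label{S3}
All estimates in this section are uniform for $\theta\in I$, and $k\ge5$. We write $o_R(1)$ for a quantity that tends to zero as $R\to\infty$ with $k$ fixed.

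\subsection{Polynomial weights}
The next bounds are of a known type \cite{ACG,GMM}. We include their proof.

\begin{lemma}\label{LemP}
We have
\begin{equation}\label{polyQ}
|Q^+(f,g)|_{X_{k-1/2}}+|f\nu[g]|_{X_{k-1/2}}\le C_k\big(|f|_{X_k}|g|_{X_{k+1/2}}+|f|_{X_{k+1/2}}|g|_{X_k}\big).
\end{equation}
If $g$ vanishes for $|v|\le R$, then
\begin{equation}\label{tail}
|Q^+(M_\theta,g)|_{X_{k-1/2}}+|M_\theta\nu[g]|_{X_{k-1/2}}\le\big(\tfrac2{k\theta}+o_R(1)\big)|g|_{X_{k+1/2}} .
\end{equation}
\end{lemma}

\begin{proof}
The terms with $\nu$ are bounded using $|\nu[g]|\le\l v\r\|\l v\r g\|_{L^1}$. For the gain term and $h\in L^2$,
\[
\int Q^+(f,g)\l v\r^{k-1/2}h\d v=\iiint|v-v_*|\l v'\r^{k-1/2}f(v_*)g(v)h(v')\d\sigma\d v\d v_* .
\]
The ratio $c=|v'-v_*|/|v-v_*|$ has law $2c\d c$ on $[0,1]$ under $\mathrm{d}\sigma$. Fix $v_*$ and $c$, and let the azimuth of $\sigma$ about $v-v_*$ be uniform. By rotation invariance about $v_*$, the image of $\mathrm{d}v$ is then $c^{-3}\d v'$. The Cauchy--Schwarz inequality gives, for $\beta\ge0$,
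\begin{equation}\label{young}
\iint\beta(c)|g(v)h(v')|\d\sigma\d v\le2\|g\|_{L^2}\|h\|_{L^2}\int_0^1\beta(c)c^{-1/2}\d c .
\end{equation}
If $|v_*|\le|v|$, then $|v-v_*|\l v'\r^{k-1/2}\le C_k\l v\r^{k+1/2}$. The other region is symmetric. This proves \eqref{polyQ}.

If $|v|>R$, the bound $\l v'\r\le c|v|+3\l v_*\r$ gives
\[
|v-v_*|\l v'\r^{k-1/2}\le\l v\r^{k+1/2}\big(1+\tfrac{|v_*|}R\big)\big(c+\tfrac{3\l v_*\r}R\big)^{k-1/2}.
\]
Insert this in \eqref{young} and integrate against $M_\theta(v_*)\d v_*$. As $R\to\infty$, the constant tends to $\frac2\theta\int_0^1c^{k-1}\d c=\frac2{k\theta}$.
\end{proof}

\subsection{A Maxwellian weight with a polynomial tail}
For $0<\delta<1/e$ define
\[
W=M_\theta+\delta\l v\r^{-2k},\qquad\lambda=|\log\delta|,\qquad\l f,g\r_W=\int\frac{fg}W\d v,\qquad|f|_\pm=|\l v\r^{\pm1/2}f|_W .
\]
Note that $|f|_{X_k}\le C_k|f|_W$ and $|f|_W\le\min(|f|_M,\delta^{-1/2}|f|_{X_k})$.

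\begin{lemma}\label{LemW}
There is $k_0(I)$ such that for each $k\ge k_0$ there is $\delta_0>0$ with the following properties, uniformly in $0<\delta\le\delta_0$.
\begin{enumerate}
\item[(a)] $|\p_\theta^iM_\theta|\le C_i\min(\l v\r^{2i},\lambda^i)\,W$ for every $i\ge0$.
\item[(b)] $|Q(f,g)|_-\le C(|f|_W|g|_++|f|_+|g|_W)$.
\item[(c)] If $f$ is microscopic, then $|\l f,\chi_i\r_W|\le C\sqrt\delta\,|f|_-$ for $0\le i\le4$, and $-\l\L f,f\r_W\ge c|f|_+^2$.
\item[(d)] $\L:X^\perp_{k+1/2}\to X^\perp_{k-1/2}$ is an isomorphism depending smoothly on $\theta$, and $|\L^{-1}f|_+\le C|f|_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $|\p_\theta^iM_\theta|\le C\l v\r^{2i}M_\theta$. If $|v|^2\ge8\theta_+\lambda$, then $M_\theta\le C\delta e^{-|v|^2/(8\theta_+)}$, so that $\l v\r^{2i}M_\theta\le CW$.

(b) Write $f=f^M+f^P$ with $f^M=fM_\theta/W$. Then
\begin{equation}\label{split}
|f^M|_M^2+\delta^{-1}|f^P|_{X_k}^2=|f|_W^2 ,
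\end{equation}
and this splitting commutes with multiplication by functions of $v$. The Cauchy--Schwarz inequality and the identity $M_\theta(v')M_\theta(v_*')=M_\theta(v)M_\theta(v_*)$ give
\[
\int\frac{Q^+(f,g)^2}{\nu[M_\theta]M_\theta}\d v\le\iint|v-v_*|\frac{f^2}{M_\theta}(v_*)\frac{g^2}{M_\theta}(v)\d v_*\d v .
\]
The loss terms are immediate, so (b) holds with $M_\theta$ in place of $W$. Apply this to $Q(f^M,g^M)$, and apply \eqref{polyQ} to $Q(f^M,g^P)+Q(f^P,g)$.

(c) Write $\chi_i=\varphi M_\theta$. Since $\int f\varphi\d v=0$, we have $\l f,\chi_i\r_W=-\delta\l f,\varphi\l v\r^{-2k}\r_W$. The first bound follows because $|\varphi\l v\r^{-2k}|_+\le C\delta^{-1/2}$.

For the second, let $f_1=f\mathbf 1_{|v|\le R}$ and $f_2=f-f_1$. Then
\[
-\l\L f,f\r_W=-\l\L f_1,f_1\r_W+\l\nu[M_\theta]f_2,f_2\r_W-\l\K f_1,f_2\r_W-\l\K f_2,f\r_W .
\]
On $\{|v|\le R\}$ we have $W/M_\theta=1+O(C_R\delta)$; assume $C_R\delta\le1$. Also $\P f_1=-\P f_2$, and $\int\l v\r^2|f_2|\d v\le o_R(1)|f|_W$. By \eqref{gap}, the first two terms together are at least
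\[
(c_1-o_R(1)-C_R\delta)|f|_+^2,
\]
where $c_1>0$ depends only on $I$.

By compactness, $\mathbf 1_{|v|>R}\K$ and $\K\mathbf 1_{|v|>R}$ have norm $o_R(1)$ on $L^2(M_\theta^{-1}\d v)$. The third term is therefore $o_R(1)|f|_W^2$. For the fourth, split $f_2$ as in \eqref{split} and use \eqref{tail}. This gives $|\K f_2|_-\le(\frac4{k\theta}+o_R(1))|f|_+$. It remains to choose $k_0$ large, then $R$ large, and then $\delta_0$ small.

(d) Let $S\in X^\perp_{k-1/2}$. By (b), (c) and the Lax--Milgram lemma, there is $f\in X^\perp_{k+1/2}$ with $\l\L f-S,h\r_W=0$ for all $h\in X^\perp_{k+1/2}$. Hence $\L f-S=\varphi W$ for some collision invariant $\varphi$. The left side is microscopic, so $\int\varphi^2W\d v=0$ and $\L f=S$. The bound follows from (c), and smoothness in $\theta$ from \eqref{polyQ}.
\end{proof}

From now on $k\ge k_0$ is fixed. We enlarge $k_0$, if necessary, so that $\frac4{k\theta}\l v\r\le\frac14\nu[M_\theta]$ for $\theta\in I$.

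\subsection{Local solutions}
Given $\eta>0$, call $F(x,v)$ \emph{admissible} if $F-M_1\in H^{N+1}X_k$ and $\sup_x\inf_{\theta\in I}|F(x)-M_\theta|_{X_k}<\eta$.

\begin{lemma}\label{LemLoc}
There is $\eta>0$, independent of $\eps$, such that every admissible datum generates a unique local solution of \eqref{BE} with $F-M_1\in\Y_T$. Nonnegativity is preserved while $F$ is admissible. If the $\Y_T$ norms stay bounded as $T\uparrow T_*<\infty$, then $F-M_1\in\Y_{T_*}$.
\end{lemma}

\begin{proof}
For small $\eta$ and admissible $\bar F$, Lemma \ref{LemP} gives, at each $x$,
\begin{equation}\label{garding}
2\l Q(\bar F,h),h\r_{X_k}\le-c|h|^2_{X_{k+1/2}}+C(1+|\bar F|^2_{X_{k+1/2}})|h|_{X_k}^2 .
\end{equation}
Choose an admissible $\bar F\in M_1+H^{N+2}X_{k+1}$ close to the datum in $H^{N+1}X_k$. Consider the linear equation
\[
\p_th+\tfrac1\eps v\cdot\nabla h-\tfrac2{\eps^2}Q(\bar F,h)=S .
\]
By \eqref{polyQ}, the commutator of $\p^\alpha$ with $Q(\bar F,\cdot)$ is bounded in $L^2X_{k-1/2}$ by
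\[
C\|\bar F-M_1\|_{H^{N+1}X_k}\|h\|_{H^{|\alpha|-1}X_{k+1/2}}+C_{\bar F}\|h\|_{H^{N+1}X_k}.
\]
Using \eqref{garding} and induction on $|\alpha|$, we get for $T\le T(\bar F,\eps)$
\[
\|h\|_{\Y_T}\le C_1\big(\|h(0)\|_{H^{N+1}X_k}+\|S\|_{L^2(0,T;H^{N+1}X_{k-1/2})}\big).
\]
Here $C_1$ depends on $\bar F$ only through $\|\bar F-M_1\|_{H^{N+1}X_k}$. The same estimate holds along the segment joining $2Q(\bar F,\cdot)$ to $-\l v\r$. The method of continuity therefore solves the linear equation.

For $F=\bar F+h$ we need $S=\eps^{-2}Q(h,h)+\eps^{-2}Q(\bar F,\bar F)-\eps^{-1}v\cdot\nabla\bar F$. By \eqref{polyQ}, this defines a contraction on a small ball of $\Y_T$, once $\bar F$ is close enough to the datum and $T$ is then taken small. Uniqueness follows from \eqref{garding}, with $\bar F$ the mean of two solutions and $h$ their difference.

Let $F^-=\max(-F,0)$. We have $\nu[F]\ge\frac12\nu[M_\theta]$ and $Q^+(F,F)\ge-2Q^+(M_\theta+|F-M_\theta|,F^-)$. Test \eqref{BE} with $-\l v\r^{2k}F^-$. Lemma \ref{LemP} bounds the collision term by the right side of \eqref{garding} with $\bar F=F$ and $h=F^-$. Gronwall's lemma gives $F^-=0$.

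Finally, under the last hypothesis, $(\p_t+\frac1\eps v\cdot\nabla+\l v\r)(F-M_1)\in L^2(0,T_*;H^{N+1}X_{k-1/2})$. This gives continuity up to $T_*$.
\end{proof}

\section{Uniform estimates}\label{S4}

\subsection{Norms and a priori assumptions}
The weight $W$ is now evaluated at $\theta(t,x)$. Let $\l\cdot,\cdot\r$ be the product of $L^2(W^{-1}\d v\d x)$, and set
\[
\|f\|_s^2=\sum_{|\alpha|\le s}\int|\p^\alpha f|_W^2\d x,\qquad\|f\|_{s,\pm}^2=\sum_{|\alpha|\le s}\int|\p^\alpha f|_\pm^2\d x .
\]
We first record some product rules. Their constants depend on $\|\theta-1\|_{H^{N+1}}$ but not on $\delta$.

By Lemma \ref{LemW}(a), each of the first two $x$-derivatives of $W^{-1/2}$ costs a factor $\lambda$. Apply the embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$ to the $L^2_v$-valued functions $W^{-1/2}\p^\beta f$. We get
\[
\big\|\,|\p^\beta f|_W|\p^\gamma h|_W\big\|_{L^2_x}\le C\lambda^2\|f\|_a\|h\|_b\quad\text{if }|\beta|\le a,\ |\gamma|\le b,\ |\beta|+|\gamma|\le a+b-2 .
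\]
The same holds with the norm $|\cdot|_+$ on either factor, or with a scalar factor. Together with Lemma \ref{LemW}(b), this gives for $1\le|\alpha|\le N+1$
\begin{equation}\label{prod}
\begin{aligned}
\|[\p^\alpha,\L]f\|_{0,-}&\le C\lambda^2\|f\|_{|\alpha|-1,+},\\
\|Q(f,h)\|_{N,-}&\le C\lambda^2(\|f\|_N\|h\|_{N,+}+\|f\|_{N,+}\|h\|_N),\\
\|Q(f,f)\|_{N+1,-}&\le C\lambda^2(\|f\|_N\|f\|_{N+1,+}+\|f\|_{N,+}\|f\|_{N+1}).
\end{aligned}
\end{equation}

Call $b(\theta,v)$ a \emph{profile} if each $|\p_\theta^ib|_+$ is bounded uniformly in $\theta\in I$ and $\delta\le\delta_0$. Products of $M_\theta$ with polynomials in $v$, with coefficients smooth in $\theta$, are profiles. So are $\hA$ and $\hB$: differentiate their defining equations in $\theta$ and use Lemma \ref{LemW}(b),(d) inductively. For a profile $b$ and a scalar $y(x)$, the chain rule reduces all estimates to products of scalar functions. No logarithm appears:
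\begin{equation}\label{prof}
\|by\|_{s,+}\le C\|y\|_{H^s},\qquad\|[\p^\alpha,b]y\|_{0,+}+\|[\p^\alpha,\L](by)\|_{0,-}\le C\|y\|_{H^N}\qquad(s,|\alpha|\le N+1).
\end{equation}
In particular $\|\P f\|_{s,+}\le C\|f\|_{s,-}$. Note also that $\bar G$ is a sum of profiles multiplied by components of $\nabla V$.

Unless stated otherwise, we take $\delta=\eps^2\le\delta_0$. Let $F-M_1\in\Y_T$ be a solution with $T\le1$. We assume that on $[0,T]$ we have $\theta\in I$ and
\begin{align}
\sup_t\big(\|\theta-1\|_{H^{N+1}}+\eps\|\psi\|_{N+1}+\|\psi\|_{H^NX_k}\big)+\Big(\int_0^T\|\psi\|^2_{N+1,+}\d t\Big)^{1/2}&\le E,\label{H1}\\
\sup_t\|g\|_N+\frac1\eps\Big(\int_0^T\|g\|_{N,+}^2\d t\Big)^{1/2}&\le\eps^{-1/4}.\label{H2}
\end{align}
The constant $E$ will be fixed at the end. The letters $K$ and $c$ denote positive constants depending only on $N,k,\theta_\pm,A_0$, while $C_E$ may also depend on $E$. We take $T$ and $\eps$ so small that
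\begin{equation}\label{small}
C_E(\sqrt T+\sqrt\eps)\le1
\end{equation}
for the finitely many constants $C_E$ that occur below. From \eqref{H1}, \eqref{dt} and \eqref{prof},
\begin{equation}\label{basic}
\sup_t\big(\|(p,u)\|_{H^N}+\|V\|_{H^{N+1}}+\|\p_t\theta\|_{H^{N-1}}+\|\psi-g\|_{N,+}\big)+\|\p_t\theta\|_{L^2_tH^N}\le C_E .
\end{equation}

At $t=0$, formula \eqref{theta} gives $\|\theta(0)-\theta^{in}\|_{H^{N+1}}\le K\eps$. Since $|\p_\theta\log W|\le C\lambda$, the weights attached to temperatures between $\theta^{in}$ and $\theta(0)$ are uniformly equivalent. Writing $\psi(0)=f^{in}_\eps+(M_{\theta^{in}}-M_{\theta(0)})/\eps$, we obtain
\begin{equation}\label{init}
\|\theta(0)-1\|_{H^{N+1}}+\|\psi(0)\|_{N+1}+\|g(0)\|_N\le K .
\end{equation}
For fixed $\eps$, the function $\l v\r^{2k}W$ is bounded above and below and is Lipschitz in $(t,x)$. The energy identities below are thus justified in $\Y_T$ by truncation in $v$ and mollification in $x$.

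\subsection{Estimates for the temperature and the microscopic part}

\begin{lemma}\label{Lem1}
Under the above assumptions,
\[
\sup_t\big(\|V\|^2_{H^{N+1}}+\eps^2\|\psi\|^2_{N+1}\big)+\int_0^T\big(\|G\|_{N+1,+}^2+\|\p_t\theta\|_{H^N}^2\big)\d t\le K .
\]
\end{lemma}

\begin{proof}
For $|\alpha|\le N+1$ put
\[
\theta_\alpha=\p^\alpha(\theta-1),\qquad f_\alpha=\theta_\alpha\chi_0+\eps\p^\alpha\psi,\qquad n_\alpha=\p^\alpha M_\theta-\theta_\alpha\chi_0 .
\]
Differentiating \eqref{kin} gives
\[
\T f_\alpha+\T n_\alpha=\L\p^\alpha G+S_\alpha,\qquad S_\alpha=[\p^\alpha,\L]G+\eps\p^\alpha Q(\psi,\psi).
\]
The right side is microscopic. Take the product with $f_\alpha/\eps$:
\begin{equation}\label{id1}
\tfrac12\ddt\|f_\alpha\|_0^2=-\frac1{2\eps}\iint\frac{\chi_0\T\theta}{W^2}f_\alpha^2\d v\d x-\frac1\eps\l\T n_\alpha,f_\alpha\r+\frac1\eps\l\L\p^\alpha G+S_\alpha,f_\alpha\r=:J_1+J_2+J_3 .
\end{equation}

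Expand $f_\alpha^2$ in $J_1$. The only term with a factor $1/\eps$ has integrand $\theta_\alpha^2\chi_0^3W^{-2}\,v\cdot\nabla\theta$. It is odd in $v$, so its integral vanishes. In the other terms containing $\theta_\alpha$ we use $|\chi_0|\le C\l v\r^2W$. In the term quadratic in $\p^\alpha\psi$ we use $|\chi_0|\le C\lambda W$. Since $\nabla\theta$ and $\p_t\theta$ are bounded by \eqref{basic},
\[
|J_1|\le C_E\big(1+\|\psi\|_{N+1}+\eps\lambda\|\psi\|^2_{N+1,+}\big).
\]

The function $n_\alpha$ is even in $v$, so $J_2=-\l\p_tn_\alpha,f_\alpha\r-\l v\cdot\nabla n_\alpha,\p^\alpha\psi\r$. For $\alpha\ne0$, $n_\alpha$ is a sum of terms $\p_\theta^iM_\theta\,\p^{\alpha_1}\theta\cdots\p^{\alpha_i}\theta$, with $i\ge2$, all $\alpha_m\neq0$ and $\sum\alpha_m=\alpha$. For $\alpha=0$ we have $\T n_0=-(\theta-1)\p_\theta\chi_0\,\T\theta$. In both cases $\|v\cdot\nabla n_\alpha\|_0\le C_E$ and $\|\p_tn_\alpha\|_0\le C_E\|\p_t\theta\|_{H^N}$. Hence
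\[
|J_2|\le C_E\big(\|\p_t\theta\|_{H^N}+\|\psi\|_{N+1}\big).
\]

For $J_3$ we write
\[
\tfrac1\eps f_\alpha=\big(\tfrac1\eps\theta_\alpha\chi_0+\p^\alpha p\,\chi_4+\p^\alpha u\cdot\chi\big)+\big([\p^\alpha,\chi_4]p+[\p^\alpha,\chi]\cdot u\big)+\p^\alpha G .
\]
The coefficients in the first bracket have $L^2_x$ norm at most $C_E/\eps$. This is compensated by the factor $\sqrt\delta=\eps$ in Lemma \ref{LemW}(c). The second bracket is bounded by $C_E$ in $\|\cdot\|_{0,+}$, by \eqref{prof}. Coercivity and Young's inequality give
\[
J_3\le-c\|\p^\alpha G\|_{0,+}^2+K\|S_\alpha\|_{0,-}^2+C_E .
\]
We estimate the commutator in $S_\alpha$ by \eqref{prof} for $\bar G$ and by \eqref{prod} for $g$. For the quadratic term we use $\|\psi\|_N\le C_E\eps^{-1/4}$, $\|\psi\|_{N,+}\le C_E+\|g\|_{N,+}$ and $\eps\|\psi\|_{N+1}\le E$. This yields
\[
\|S_\alpha\|_{0,-}\le C_E+C_E\lambda^2\big(\|g\|_{N,+}+\eps^{3/4}\|\psi\|_{N+1,+}\big),\qquad\int_0^T\|S_\alpha\|_{0,-}^2\d t\le C_E(T+\eps).
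\]

Integrating \eqref{id1} and using \eqref{init} and \eqref{small}, we find
\[
\sup_t\|f_\alpha\|_0^2+c\int_0^T\|\p^\alpha G\|_{0,+}^2\d t\le K+C_E(\sqrt T+\sqrt\eps)\le K .
\]
To separate the two parts of $f_\alpha$, note that
\[
\int(|v|^2-5\theta)f_\alpha\d v=\tfrac5\theta\theta_\alpha+3\eps\big(\p^\alpha p-\theta\,\p^\alpha(p/\theta)\big).
\]
The last term is $O(C_E\eps)$ in $L^2$, since at most $N$ derivatives fall on $p$. This bounds $\theta_\alpha$, then $\eps\p^\alpha\psi$, and then $V$. The bound on $\p_t\theta$ follows from \eqref{dt} and \eqref{small}.
\end{proof}

From now on, the constants in \eqref{dt}, \eqref{prod} and \eqref{prof} are of type $K$.

\subsection{Estimates for the remainder equation}
Let $y=\|(p,u)\|_{L^2(0,T;H^{N+1})}$. It matters that the next bound is linear in $y$ rather than quadratic.

\begin{lemma}\label{Lem2}
There is an exponent $m=m(N)$ such that, for both $\delta=\eps^2$ and $\delta=\delta_0$,
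\[
\sup_t\|g\|_N^2+\frac1{\eps^2}\int_0^T\|g\|_{N,+}^2\d t\le K\lambda^m(1+y).
\]
In particular, taking $\delta=\delta_0$,
\begin{equation}\label{rbound}
\sup_t\|g\|_{H^NX_k}^2+\|g/\eps\|^2_{L^2_tH^NX_{k+1/2}}+\|r\|^2_{L^2_tH^N}\le K(1+y).
\end{equation}
\end{lemma}

\begin{proof}
The norms decrease as $\delta$ increases, so all earlier bounds hold for both values. Let $|\alpha|\le N$, and denote $\p^\alpha$ by a subscript. Apply $\p^\alpha$ to \eqref{rem} and take the product with $g_\alpha/\eps^2$. We integrate by parts in time through the identity
\[
g_\alpha\p_tG_\alpha=\tfrac12\p_t(g_\alpha^2-\bar G_\alpha^2)+G_\alpha\p_t\bar G_\alpha .
\]
Lemma \ref{LemW} and \eqref{prod} then give
\begin{equation}\label{id2}
\begin{aligned}
\tfrac12\ddt\big(\|g_\alpha\|_0^2-\|\bar G_\alpha\|_0^2\big)+\frac c{\eps^2}\|g_\alpha\|_{0,+}^2\le{}&\frac{K\lambda^4}{\eps^2}\|g\|^2_{|\alpha|-1,+}+K\|\mathcal R\|_{N,-}^2+|\l G_\alpha,\p_t\bar G_\alpha\r|\\
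&+K\lambda\|\p_t\theta\|_{L^\infty}\big(\|g\|_N^2+\|\bar G\|_N^2\big).
\end{aligned}
\end{equation}
The first term on the right is absent if $\alpha=0$. Lemma \ref{Lem1} gives $\|\bar G\|_N\le K$. The time integral of the last term is therefore at most $C_E\lambda(T+\eps)$.

If $\alpha\ne0$, we move one $x$-derivative from $\p_t\bar G_\alpha$ onto $G_\alpha/W$. We then use the conservation laws in the form \eqref{dt}. For every $\alpha$ this gives
\[
|\l G_\alpha,\p_t\bar G_\alpha\r|\le K\lambda\|G\|_{N+1}\|\p_tV\|_{H^N}\le K\lambda\|G\|_{N+1}\big(\|(p,u)\|_{H^{N+1}}+\|G\|_{N+1}\big).
\]
By Lemma \ref{Lem1}, the time integral is at most $K\lambda(1+y)$.

To estimate $\mathcal R$, split $\psi=(\psi-g)+g$. From \eqref{prod}, \eqref{prof}, \eqref{H2} and \eqref{basic},
\[
\|\mathcal R\|_{N,-}\le K\|G\|_{N+1,+}+C_E\lambda^2\big(1+\eps^{-1/4}\|g\|_{N,+}\big)+C_E\eps\|\p_t\theta\|_{H^N}.
\]
Hence $\int_0^T\|\mathcal R\|_{N,-}^2\d t\le K+C_E\lambda^4(T+\eps)\le K\lambda^4$. We conclude by integrating \eqref{id2}, using \eqref{init} and induction on $|\alpha|$.
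\end{proof}

\subsection{Estimates for the pressure and the velocity}
Ordinary derivatives have singular commutators with the acoustic operator. In the spirit of \cite{MS}, we use operators adapted to it. On scalars and vector fields, respectively, let
\[
\Delta_0f=\dv(\theta\nabla f),\qquad\Delta_1f=\nabla\dv(\theta f)-\theta^{-1}\curl(\theta^2\curl f),\qquad\Lambda_i=(1-\Delta_i)^{N/2}.
\]
Since $\curl\nabla=0$ and $\dv\curl=0$,
\begin{equation}\label{inter}
\Lambda_1\nabla f=\nabla\Lambda_0f,\qquad\dv(\theta\Lambda_1f)=\Lambda_0\dv(\theta f).
\end{equation}

\begin{lemma}\label{Lem3}
For $i=0,1$ and $s=-1,0,1$,
\[
\|\Lambda_if\|_{H^s}\le K\|f\|_{H^{N+s}},\quad\|f\|_{H^N}\le K\|\Lambda_if\|_{L^2},\quad\|[\p_t,\Lambda_i]f\|_{L^2}\le K\|\p_t\theta\|_{H^N}\|f\|_{H^N}.
\]
Moreover,
\[
\mathcal D:=\tfrac25(\Lambda_0\dv q_1,\Lambda_0p)+(\Lambda_1\dv\Sigma_1,\theta\Lambda_1j)\ge c\|(p,u)\|^2_{H^{N+1}}-K\|(p,u,r)\|_{H^N}^2 .
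\]
\end{lemma}

\begin{proof}
Both $\Delta_i$ have principal part $\theta\Delta$. Therefore
\[
\Lambda_i=\theta^{N/2}(-\Delta)^{N/2}+\sum_{|\beta|<N}a_\beta\p^\beta ,
\]
where $a_\beta$ is a polynomial in $\theta^{\pm1}$ and the derivatives of $\theta$, with at most $N-|\beta|$ derivatives in each monomial. Up to an additive constant, $a_\beta$ is bounded by $K$ in $H^{|\beta|+1}$. Also $\|\p_ta_\beta\|_{H^{|\beta|}}\le K\|\p_t\theta\|_{H^N}$. By the Sobolev product rules, the sum maps $H^{N-1}$ to $L^2$ and $H^N$ to $H^1$. The first and third bounds follow.

The operators $\Delta_0$ and $\Delta_1$ are nonpositive in $L^2(\mathrm{d}x)$ and $L^2(\theta\d x)$, respectively. Hence $\|f\|_{L^2}\le K\|\Lambda_if\|_{L^2}$. Combining this with $\|f\|_{H^N}\le K(\|\Lambda_if\|_{L^2}+\|f\|_{H^{N-1}})$ and interpolation gives the second bound.

Finally, insert \eqref{const} in $\mathcal D$ and put $(\tilde p,\tilde u)=(-\Delta)^{N/2}(p,u)$. Since $\dv D(u)=\Delta u+\frac13\nabla\dv u$, the principal terms give
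\[
\int\theta^N\Big(\tfrac4{25}\theta\kappa|\nabla\tilde p|^2+\mu|\nabla\tilde u|^2+\tfrac13\mu|\dv\tilde u|^2\Big)\d x .
\]
By the mapping properties above, all other terms are bounded by $K\|(p,u)\|_{H^{N+1}}\|(p,u,r)\|_{H^N}$. Young's inequality finishes the proof.
\end{proof}

Recall that $\zeta=\frac{2\kappa}{5\theta}\nabla\theta$, and set $p_N=\Lambda_0p$, $j_N=\Lambda_1j$, $\zeta_N=\Lambda_1\zeta$. By \eqref{const}, we have $u+\frac25q=\theta(j-\zeta)+\frac25\eps q_1$. So \eqref{CL} and \eqref{inter} give
\begin{equation}\label{ac}
\begin{cases}
\tfrac35\p_tp_N+\frac1\eps\dv(\theta j_N)+\tfrac25\Lambda_0\dv q_1=\frac1\eps\dv(\theta\zeta_N)+\tfrac35[\p_t,\Lambda_0]p,\\[1mm]
\p_tj_N+\frac1\eps\nabla p_N+\Lambda_1\dv\Sigma_1=[\p_t,\Lambda_1]j .
\end{cases}
\end{equation}
The first equation holds in $H^{-1}$ and the second in $L^2$. We also have $\|\zeta_N\|_{L^2}\le K$. The next lemma treats the singular source.

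\begin{lemma}\label{Lem4}
We have
\begin{align*}
-\tfrac1\eps(\theta\zeta_N,\nabla p_N)\le{}&\ddt(\theta\zeta_N,j_N)+C_E\|\p_t\theta\|_{H^N}\\
&+K\big(\|\p_t\theta\|_{H^N}+\|G\|_{N+1}\big)\big(\|(p,u)\|_{H^{N+1}}+\|r\|_{H^N}\big).
\end{align*}
\end{lemma}

\begin{proof}
By the momentum equation in \eqref{ac}, the left side equals
\[
\ddt(\theta\zeta_N,j_N)-(\p_t(\theta\zeta_N),j_N)-(\theta\zeta_N,[\p_t,\Lambda_1]j)+(\theta\zeta_N,\Lambda_1\dv\Sigma_1).
\]
Lemma \ref{Lem3} gives $\|\p_t(\theta\zeta_N)\|_{H^{-1}}\le K\|\p_t\theta\|_{H^N}$ and $\|j_N\|_{H^1}\le K\|u\|_{H^{N+1}}$. This controls the second term. The third is at most $C_E\|\p_t\theta\|_{H^N}$.

In the fourth term, neither factor can take another derivative with a uniform bound. Instead we use $\zeta=\frac2{5\theta}(\eps q_1-q)$ and $\eps\Sigma_1=\Sigma$ to write it as
\[
\tfrac25\big(\theta\Lambda_1(q_1/\theta),\Lambda_1\dv\Sigma\big)-\tfrac25\big(\theta\Lambda_1(q/\theta),\Lambda_1\dv\Sigma_1\big).
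\]
The first pairing is in $L^2$, and the second is between $H^1$ and $H^{-1}$. Their sum is at most
\[
K\big(\|q_1\|_{H^N}\|\Sigma\|_{H^{N+1}}+\|q\|_{H^{N+1}}\|\Sigma_1\|_{H^N}\big).
\]
Since $q$ and $\Sigma$ are moments of $G$, the claim follows from \eqref{const}.
\end{proof}

\begin{lemma}\label{Lem5}
We have $\sup_t\|(p,u)\|_{H^N}+y\le K$.
\end{lemma}

\begin{proof}
Pair \eqref{ac} with $(p_N,\theta j_N)$. The singular terms on the left cancel, so
\[
\tfrac12\ddt\int\big(\tfrac35p_N^2+\theta|j_N|^2\big)\d x+\mathcal D\le-\tfrac1\eps(\theta\zeta_N,\nabla p_N)+C_E\|\p_t\theta\|_{H^N}.
\]
Integrate in time and apply Lemmas \ref{Lem1}, \ref{Lem3} and \ref{Lem4}. The boundary term satisfies $|(\theta\zeta_N,j_N)|\le K\|j_N\|_{L^2}$. The integrals of $C_E\|\p_t\theta\|_{H^N}$ and $K\|(p,u)\|_{H^N}^2$ are at most $C_E\sqrt T\le1$. Young's inequality and \eqref{rbound} give
\[
\sup_t\|(p,u)\|_{H^N}^2+y^2\le K\big(1+\|r\|^2_{L^2_tH^N}\big)\le K(1+y).
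\]
The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}
Lemmas \ref{Lem1} and \ref{Lem5}, together with \eqref{rbound} and \eqref{prof}, bound the left side of \eqref{H1} by a constant $K_*$ independent of $E$. We may assume that $K_*$ also bounds its initial value. Fix $E=2K_*$, and then choose $T$ and $\eps_0$ according to \eqref{small}.

By Lemmas \ref{Lem2} and \ref{Lem5}, the left side of \eqref{H2} is at most $K|\log\eps|^{m/2}$. This is less than $\frac12\eps^{-1/4}$ for small $\eps$. Also $|\theta-\theta^{in}|\le K\eps+C_ET$ and $|F-M_\theta|_{X_k}\le C_E\eps$. After decreasing $T$ and $\eps_0$, the temperature stays in a compact subset of the interior of $I$, and $|F-M_\theta|_{X_k}\le\eta/2$.

By Lemma \ref{LemLoc} and \eqref{init}, the a priori assumptions hold for a short time. We have shown that they are strictly improved on every interval $[0,T']\subset[0,T]$ on which they hold. They also bound the $\Y_{T'}$ norm. By continuity and Lemma \ref{LemLoc}, the solution extends to $[0,T]$, is unique and nonnegative, and satisfies the stated bounds. \qed

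\section{Derivation of the ghost effect system}\label{S5}
We restore the subscript $\eps$ and take a sequence $\eps\to0$. Lemma \ref{Lem1} and the Arzel\`a--Ascoli theorem give a subsequence along which $\theta_\eps\to\theta$ in $C([0,T];H^N_{loc})$. The limit satisfies $\theta(0)=\theta^{in}$ and $\|\theta(t)-1\|_{H^{N+1}}\le K$ for all $t$.

\subsection{Decay of acoustic waves}
We use two published results.
\begin{itemize}
\item \emph{Koch--Tataru} \cite{KT}, in dimension three. If $a\in L^2\cap L^\infty(\R^3)$ is real, then $-\Delta+a$ has no positive eigenvalue.
\item \emph{The RAGE theorem} \cite[Theorem XI.115]{RS}. Let $H$ be self-adjoint, and let $P_c$ be the projection on its continuous subspace. Let $C$ be bounded, with $C(H+i)^{-1}$ compact. Then there is a function $\omega(S)\to0$ as $S\to\infty$ such that, for all $U\in D(H)$,
\[
\frac1S\int_{-S}^S\|Ce^{isH}P_cU\|^2\d s\le\omega(S)\|(H+i)U\|^2 .
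\]
\end{itemize}
For earlier use of the RAGE theorem in low Mach number limits, see \cite{Fei}.

\begin{lemma}\label{LemAc}
Let $w_\eps=u_\eps-\frac25\kappa(\theta_\eps)\nabla\theta_\eps$. Then $p_\eps\to0$ and $\dv w_\eps\to0$ in $L^2(0,T;L^2_{loc})$.
\end{lemma}

\begin{proof}
The pair $U_\eps=(p_\eps,w_\eps)$ is bounded in $L^\infty_tH^N$. By \eqref{CL} and \eqref{const},
\[
\eps\p_tU_\eps+\mathcal A_{\theta_\eps}U_\eps=\eps f_\eps,\qquad\mathcal A_\theta(p,w)=(\tfrac53\dv w,\theta\nabla p).
\]
Omitting subscripts, the source is $f=(-\frac23\dv q_1,\ w\p_t\theta/\theta-\theta\dv\Sigma_1-\theta\p_t\zeta)$. It is bounded in $L^2_tH^{N-1}$.

Fix $t<T$ and write $\theta=\theta(t)$. The operator $\mathcal A_\theta$, with domain $\{p\in H^1,\ \dv w\in L^2\}$, is skew-adjoint for the squared norm $\int(\frac35|p|^2+|w|^2/\theta)\d x$. Elements of its kernel have $p=0$. An eigenvector with nonzero eigenvalue would give $0\ne p\in H^2$ with $-\dv(\theta\nabla p)=\gamma p$ and $\gamma>0$. Then $\varphi=\sqrt\theta\,p$ would satisfy
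\[
-\Delta\varphi+a\varphi=\gamma\varphi,\qquad a=\frac{\Delta\sqrt\theta}{\sqrt\theta}+\gamma\Big(1-\frac1\theta\Big)\in L^2\cap L^\infty,
\]
which the Koch--Tataru theorem excludes.

Let $B$ be a ball and put $e(U)=\|p\|_{L^2(B)}^2+\|\dv w\|^2_{L^2(B)}$. The operator $C(p,w)=(\mathbf 1_Bp,0)$ vanishes on the kernel of $\mathcal A_\theta$, and it is relatively compact by Rellich's theorem. Apply the RAGE theorem to $U$ and to $\mathcal A_\theta U$. We get
\begin{equation}\label{rage}
\frac1S\int_0^Se\big(\exp(-s\mathcal A_\theta)U\big)\d s\le\omega_t(S)\|U\|_{H^2}^2,\qquad\lim_{S\to\infty}\omega_t(S)=0 .
\end{equation}

Now consider $U_\eps(t+\eps s)$ for $0\le s\le S$. The source in its equation is $O(\sqrt\eps)$ in $L^2(0,S;H^{N-1})$. Hence these functions are relatively compact in $C([0,S];H^1_{loc})$. Each limit point lies in $L^\infty(0,S;H^N)$ and solves $\p_sU+\mathcal A_\theta U=0$. It thus equals $\exp(-s\mathcal A_\theta)U(0)$, with $\|U(0)\|_{H^2}\le K$. By \eqref{rage},
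\[
e_S(t):=\limsup_{\eps\to0}\frac1S\int_0^Se(U_\eps(t+\eps s))\d s\le K^2\omega_t(S).
\]
The function $e(U_\eps)$ is uniformly bounded, and we extend it by zero beyond $T$. Averaging in $s$ changes its time integral by $O(\eps S)$. Fatou's lemma therefore gives
\[
\limsup_{\eps\to0}\int_0^Te(U_\eps)\d t\le\int_0^Te_S\d t .
\]
The right side tends to zero as $S\to\infty$, by dominated convergence.
\end{proof}

\subsection{The limiting stress}
Write $\mathcal S[f]=\int v\otimes v\,\L^{-1}\P^\perp f\d v$. This is a bounded map from $X_{k-1/2}$ to traceless symmetric matrices.

\begin{lemma}\label{LemS}
Let $\psi=u\cdot\chi+\hB\cdot\nabla\theta$. Up to a multiple of the identity,
\[
\mathcal S\big[v\cdot\nabla(\hB\cdot\nabla\theta)+(v\cdot\nabla\theta)\,u\cdot\p_\theta\chi-Q(\psi,\psi)\big]=\rho u\otimes u+\tau_1\nabla^2\theta+\tau_2\nabla\theta\otimes\nabla\theta .
\]
\end{lemma}

\begin{proof}
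Let $f^s(v)=f(v-su)$, and note that $\chi=-\nabla_vM_\theta$.

\emph{Terms quadratic in $u$.} Differentiate $Q(M_\theta^s,M_\theta^s)=0$ twice at $s=0$. This gives $-Q(u\cdot\chi,u\cdot\chi)=\frac12\L(u\cdot\nabla_v)^2M_\theta$. The contribution is thus the traceless part of $\frac12\int v\otimes v\,(u\cdot\nabla_v)^2M_\theta\d v=\rho u\otimes u$.

\emph{Terms linear in $u$.} Translation invariance gives $2Q(M_\theta^s,\hB_i^s)=(v_i\chi_0)^s$. Hence, as $s\to0$,
\[
\L\frac{\hB_i^s-\hB_i}s\longrightarrow-u_i\chi_0+v_i\,u\cdot\p_\theta\chi-2Q(u\cdot\chi,\hB_i)\quad\text{in }X_{k-1/2}.
\]
Since $\hB_i$ is odd and microscopic, all its moments of degree at most two vanish. The same is then true of $\hB_i^s$. So $\mathcal S$ annihilates the left side, and therefore the limit. As $\P^\perp\chi_0=0$, the terms linear in $u$ contribute nothing.

\emph{Terms without $u$.} These are the values at $Z=\nabla^2\theta$ and $Z=\nabla\theta\otimes\nabla\theta$, respectively, of the maps
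\[
Z\mapsto\sum_{i,m}Z_{im}\mathcal S[v_i\hB_m],\qquad Z\mapsto\sum_{i,m}Z_{im}\mathcal S[v_i\p_\theta\hB_m-Q(\hB_i,\hB_m)] .
\]
Both maps act on symmetric matrices, commute with rotations, and have traceless values. By Schur's lemma, each is a multiple of the projection on traceless matrices. The choice $Z=e_1\otimes e_2+e_2\otimes e_1$ identifies the multiples as $\tau_1$ and $\tau_2$ in \eqref{coef}.
\end{proof}

\subsection{Proof of Theorem \ref{main}(ii)}

\emph{Strong convergence.} Since $\zeta_\eps$ is a gradient, $z_\eps:=\mathbb Pj_\eps=\mathbb P(w_\eps/\theta_\eps)$. By \eqref{CL},
\begin{equation}\label{z}
\p_tz_\eps+\mathbb P\dv\Sigma_{1,\eps}=0 ,
\end{equation}
and $\Sigma_{1,\eps}$ is bounded in $L^2_tH^N$. Along a subsequence, $z_\eps(t)\rightharpoonup z(t)$ in $L^2$ for every $t$, with $z(0)=\mathbb Pj^{in}$. By Lemma \ref{LemAc}, we may also assume that $\dv w_\eps(t)\to0$ in $L^2_{loc}$ for almost every $t$.

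For such $t$, each weak limit point $w$ of $w_\eps(t)$ in $H^N$ satisfies $\dv w=0$ and $\mathbb P(w/\theta(t))=z(t)$. The map $w\mapsto\mathbb P(w/\theta)$ is coercive on divergence-free fields, so $w$ is uniquely determined. Rellich's theorem and dominated convergence give
\[
u_\eps\to u:=w+\tfrac25\kappa(\theta)\nabla\theta\quad\text{in }L^2(0,T;H^{N-1}_{loc}).
\]
By interpolation, $p_\eps\to0$ in the same space. From \eqref{Gbar} and \eqref{rbound}, we then get $G_\eps\to\hB\cdot\nabla\theta$ and $\psi_\eps\to\psi:=u\cdot\chi+\hB\cdot\nabla\theta$ in $L^2(0,T;H^{N-1}_{loc}X_{k+1/2})$.

\emph{The limit equations.} The mass law in \eqref{CL} and the identity $\dv w=0$ give the first line of \eqref{ghost}. By \eqref{rbound}, a subsequence of $g_\eps/\eps$ has a microscopic weak limit $h$ in $L^2(0,T;H^NX_{k+1/2})$. Divide \eqref{rem} by $\eps$. The term $\eps\p_tG_\eps$ tends to zero in distributions, and the quadratic term converges by \eqref{polyQ}. Hence
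\[
\L h=\P^\perp\big[v\cdot\nabla(\hB\cdot\nabla\theta)+(v\cdot\nabla\theta)\,u\cdot\p_\theta\chi\big]-Q(\psi,\psi).
\]
By \eqref{const} and Lemma \ref{LemS}, $\Sigma_{1,\eps}$ converges weakly to the traceless part of $\Pi$. Passing to the limit in \eqref{z} gives the momentum equation with the stated initial value.

\emph{Uniqueness.} Any solution in the class of the theorem satisfies
\[
\p_t\theta+u\cdot\nabla\theta=\tfrac25\theta\dv(\kappa\nabla\theta),\qquad\p_t\mathbb P(w/\theta)+\mathbb P\dv\Pi=0,\qquad\dv w=0,
\]
where $w=u-\frac25\kappa\nabla\theta$. In particular $\p_t\theta$ is bounded. Inverting $w\mapsto\mathbb P(w/\theta)$ shows that $\p_tw\in L^\infty_tL^2$.

Let $(\tilde\theta,\tilde w)$ be the difference of two solutions, indexed by $1$ and $2$. Then $\p_t\tilde\theta-\frac25\theta_1\kappa(\theta_1)\Delta\tilde\theta=O(|\tilde\theta|+|\nabla\tilde\theta|+|\tilde w|)$. Testing with $(1-\Delta)\tilde\theta$, and then using the equation for $\p_t\tilde\theta$, we get
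\[
\ddt\|\tilde\theta\|_{H^1}^2+c\big(\|\tilde\theta\|_{H^2}^2+\|\p_t\tilde\theta\|_{L^2}^2\big)\le C\big(\|\tilde\theta\|_{H^1}^2+\|\tilde w\|_{L^2}^2\big).
\]
Next, $\Pi_1-\Pi_2=-\mu(\theta_1)D(\tilde w)+O(|\tilde w|+|\tilde\theta|+|\nabla\tilde\theta|+|\nabla^2\tilde\theta|)$. We also have
\[
\frac{w_1}{\theta_1}-\frac{w_2}{\theta_2}=\frac{\tilde w}{\theta_1}-\frac{w_2\tilde\theta}{\theta_1\theta_2},
\]
and the time derivative of the last term is bounded in $L^2$ by $C(\|\tilde\theta\|_{H^2}+\|\p_t\tilde\theta\|_{L^2})$. Testing the difference of the momentum equations with $\tilde w$ therefore gives
\[
\ddt\int\frac{|\tilde w|^2}{\theta_1}\d x\le C\big(\|\tilde w\|_{L^2}^2+\|\tilde\theta\|_{H^2}^2+\|\p_t\tilde\theta\|_{L^2}^2\big).
\]
Add a large multiple of the first inequality to the second. Gronwall's lemma gives $\tilde\theta=0$ and $\tilde w=0$. The limit is thus independent of the subsequence, and the whole family converges. \qed

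\end{document}
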